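\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\nb}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The optimal exponent for the number variance of i.i.d. matrices}
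\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a real or complex $N\times N$ matrix with independent, identically distributed entries. We show that the number of its eigenvalues in a regular domain inside the bulk has variance at most $N^{1/2+\xi}$, for every $\xi>0$. Up to the factor $N^\xi$ this is the perimeter law of the Ginibre ensemble. The result holds for each individual domain, on all scales, and for discrete entry distributions. The main estimate shows that microscopic increments of $\log|\det(X-z)|$ decorrelate at least like the inverse of their distance.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $N\times N$ matrix with independent, identically distributed (i.i.d.) centered entries of variance $1/N$, and let $\sigma_1,\dots,\sigma_N$ be its eigenvalues. By the circular law, the number $\cN_\Omega$ of eigenvalues in a subdomain $\Omega$ of the unit disk $\D$ is close to $N|\Omega|/\pi$. For independent points the variance of this count would be of order $N$. A point process is called \emph{hyperuniform} if the variance is of smaller order. It is of \emph{class I} if the variance is comparable to the perimeter of $\Omega$ measured in units of the particle spacing, which here means order $\sqrt N$; see \cite{Tor}. We prove that all i.i.d. matrices with bounded moments satisfy the class I bound on the level of exponents.

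\begin{theorem}[Informal statement]
For every regular domain $\Omega$ in the bulk of the spectrum, every $\xi>0$ and all large $N$,
\[
\Var(\cN_\Omega)\le \E\Big(\cN_\Omega-\frac{N|\Omega|}{\pi}\Big)^2\le N^{1/2+\xi}.
\]
\end{theorem}

For Gaussian entries the order $\sqrt N$ follows from explicit formulas. See \cite{Rid,CE} for the complex Ginibre ensemble and \cite{BL} for disks in the real one. For general entries, the fluctuations of smooth linear statistics were identified in \cite{CEScomplex,CESreal,CESmeso}. Hyperuniformity was first proved by Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK}. For macroscopic domains they obtained $\Var(\cN_\Omega)\le N^{1-q+\xi}$, with $q=1/40$ in the complex case and $q=1/106$ in the real case, and they left the expected value $q=1/2$ open. Lachi\`eze-Rey \cite{LR} then deduced from the smooth case that, for complex entries, the number variance in disks of radius $RN^{-1/2}$ is at most $R^{1+o(1)}$. His bound holds after averaging over the center of the disk, and for mesoscopic radii $R\le N^b$ with $b<1/8$. We obtain the same exponent without averaging, in the whole range $1\le R\lesssim N^{1/2}$, for general shapes and in both symmetry classes.

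As in \cite{CEK}, we bound the indicator of $\Omega$ from both sides by smooth functions and apply Girko's formula \cite{Gir}. The boundary of a macroscopic domain consists of about $\sqrt N$ microscopic arcs. It therefore suffices to show that the contributions of two arcs at distance $dN^{-1/2}$ have correlation at most about $1/d$. In \cite{CEK} the small singular values are decorrelated by coupling Dyson Brownian motions, following \cite{CEScomplex,BCH}, which gives $d^{-1/10}$. Further losses come from the sub-microscopic smoothing of the indicator.

We use two different mechanisms. The first is to condition on all but a large fixed number of rows. Averaging over the remaining rows makes the log-determinant a smooth function both of $z$ and of the other entries, with an error of order $1/d$. This removes the cost of the sharp cut-off, and it allows a moment comparison at the required precision. The second is to follow the heat extension of $\log|\det|$ along a matrix Brownian motion of duration $s$. The Brownian increments produce a correlation of order $Ns/d^2$, while the memory of the initial matrix produces at most $1/(Ns)$. The choice $Ns=d$ gives $1/d$.

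Several ingredients come from earlier work. Nguyen and Vu \cite{NV} replaced a few rows of a random determinant by Gaussian ones. Singular vector overlaps were used to control correlations along the Brownian flow in \cite{CEScomplex}. The comparison step is a four moment argument \cite{TV15}, with approximately matching fourth moments as in \cite{EYY} and with the interpolation of \cite{KY}. The formula for the law of a null vector in Lemma~\ref{lem:grad} is a relative of the partial Schur decomposition used in \cite{MO}. The estimates that we take as input are listed in Proposition~\ref{prop:input}.

\subsection*{Notations and conventions}
We write $\langle A\rangle$ for the normalized trace, $A^{\mathfrak t}$ for the transpose, $\lambda_1(A)$ for the smallest singular value, and $\ell(A):=\log|\det A|$. The disk with center $w$ and radius $\varrho$ is $D(w,\varrho)$, and $\nb_h(S)$ is the $h$-neighborhood of a set $S$. For a random variable, $\|\cdot\|_p$ is the $L^p(\Prob)$ norm. The relation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $N$. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $a\prec b$ if, for each $\xi>0$, we have $|a|\le N^\xi b$ with very high probability. This notation is also used for deterministic $a$. In an expression $N^{C\eps}$ the constant $C$ is always absolute.

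\section{Main results}

An \emph{i.i.d. matrix} has independent entries distributed as $N^{-1/2}\chi$. The law of $\chi$ may depend on $N$ and is subject to the following condition.

\begin{assumption}\label{ass:chi}
We have $\E\chi=0$, $\E|\chi|^2=1$ and $\E|\chi|^p\le C_p$ for all $p$. Either $\chi$ is real (the real case), or $\E\chi^2=0$ (the complex case).
\end{assumption}

No density is required. For the domain we only need a bound on the area of neighborhoods of its boundary.

\begin{assumption}\label{ass:Omega}
Fix $\delta,C_0>0$ and $\alpha\in[0,1/2]$. The Borel set $\Omega=\Omega_N\subset(1-\delta)\D$ has diameter at most $C_0N^{-\alpha}$, and
\[
|\nb_h(\partial\Omega)\cap D(w,\varrho)|\le C_0h\varrho\qquad\text{for all } w\in\C,\ 0<h\le\varrho .
\]
\end{assumption}

This covers all convex sets and all rescaled copies of a fixed domain with piecewise $C^2$ or Lipschitz boundary. It is the kind of covering bound that \cite{CEK} extracts from the smoothness of the boundary.

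\begin{theorem}[Complex case]\label{thm:complex}
Let $X$ be a complex i.i.d. matrix and let $\Omega$ satisfy Assumption~\ref{ass:Omega}. For every $\xi>0$ and all sufficiently large $N$,
\begin{equation}\label{eq:main}
\Var(\cN_\Omega)\le\E\Big(\cN_\Omega-\frac{N|\Omega|}{\pi}\Big)^2\le N^{1/2-\alpha+\xi}.
\end{equation}
\end{theorem}

In the real case we require, as in \cite{CEK}, that the boundary meets the real axis transversally. We use the following form of this condition.

\begin{assumption}\label{ass:real}
For all $0<h\le\varrho$ we have $|\nb_h(\partial\Omega)\cap\{|\Im z|\le\varrho\}|\le C_0h\varrho$.
\end{assumption}

\begin{theorem}[Real case]\label{thm:real}
The bound \eqref{eq:main} also holds for real i.i.d. matrices, provided that $\Omega$ satisfies Assumptions~\ref{ass:Omega} and~\ref{ass:real}.
\end{theorem}

\begin{remark}
(i) In the notation of \cite{CEK}, these theorems replace $q_0=1/20$ by $q_0=1$ and remove the additional term in the real case. They also locate $\E\cN_\Omega$ up to an error $N^{1/4-\alpha/2+\xi}$.

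(ii) The exponent is optimal. For the complex Ginibre ensemble and a centered disk of radius $N^{-\alpha}/2$, the variance is of order $N^{1/2-\alpha}$; see \cite{Rid}.

(iii) We do not remove the factor $N^\xi$, and we do not treat domains that reach the unit circle.
\end{remark}

\section{Proof strategy}\label{sec:strategy}

We treat both symmetry classes together. From now on all parameters $z,z',w,w'$ lie in the \emph{bulk}, by which we mean within distance $o(1)$ of $(1-\delta/2)\D$. Set
\[
\Phi(z):=\ell(X-z)-\frac N2(|z|^2-1),\qquad \Phi[z,w]:=\Phi(z)-\Phi(w).
\]
For a real test function $f\in C_c^\infty(\D)$, Girko's formula reads
\begin{equation}\label{eq:girko}
L_N(f):=\sum_i f(\sigma_i)-\frac N\pi\int f=\frac1{2\pi}\int\Delta f(z)\,\Phi(z)\,\dif^2z .
\end{equation}
We measure separation by
\[
d(z,z'):=1+\sqrt N\times\begin{cases}|z-z'|&\text{in the complex case},\\
\min\{|z-z'|,|z-\bar z'|,|\Im z|,|\Im z'|\}&\text{in the real case}.\end{cases}
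\]
Note that $d\le3\sqrt N$. We call $\chi$, and the corresponding matrix, \emph{smoothed} if for some fixed $L$
\begin{equation}\label{eq:smoothed}
\sup_{y\in\C}\Prob(|\chi-y|\le x)\le N^Lx\qquad\text{for all }x>0 .
\end{equation}
This is a technical condition, which we remove in Section~\ref{sec:proofmain}. The central estimate is the following.

\begin{proposition}[Decorrelation of increments]\label{prop:incr}
Let $X$ be a smoothed i.i.d. matrix. Uniformly in $|z-w|\le N^{-1/2}$ and $|z'-w'|\le N^{-1/2}$,
\[
\big|\E\,\Phi[z,w]\,\Phi[z',w']\big|\prec\frac1{d(z,z')} .
\]
\end{proposition}

This handles test functions that are smooth on a scale close to $N^{-1/2}$. To reach the indicator, fix $\eps\in(0,1/100)$ and put
\[
R:=N^{1/2-\alpha},\qquad r:=N^{-1/2-3\eps},\qquad r_0:=N^{-\eps}r,\qquad h:=N^{-3/4}.
\]
Let $f_+$ and $f_-$ be the convolutions of the indicators of $\nb_h(\Omega)$ and $\Omega\setminus\nb_h(\partial\Omega)$ with a nonnegative mollifier supported in $D(0,h)$. Then $f_-\le\mathbf 1_\Omega\le f_+$, the three functions agree outside $\nb_{3h}(\partial\Omega)$, and $|\nabla^jf_\pm|\lesssim h^{-j}$.

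Next fix an integer $p\ge2/\eps$. Choose an even real function $\omega\in C_c^\infty(\D)$ with integral one whose moments of orders $1,\dots,p-1$ vanish, and let $\omega_0:=r_0^{-2}\omega(\cdot/r_0)$.

\begin{proposition}[Removal of the sub-microscopic scales]\label{prop:rough}
Let $X$ be a smoothed i.i.d. matrix, let $\Omega$ be as in Theorem~\ref{thm:complex} or~\ref{thm:real}, and let $f\in\{f_+,f_-\}$. Then
\[
\E\,L_N(f-f*\omega_0)^2\lesssim N^{C\eps}R .
\]
\end{proposition}

\subsection{Proof of Theorems~\ref{thm:complex} and~\ref{thm:real}}\label{sec:proofmain}

Assumption~\ref{ass:Omega} gives $N\int(f_+-f_-)\lesssim N^{1-\alpha}h\le R^{1/2}$. Hence
\[
\big|\cN_\Omega-N|\Omega|/\pi\big|\le|L_N(f_+)|+|L_N(f_-)|+O(R^{1/2}).
\]
Since $\eps$ is arbitrary, it suffices to prove $\E L_N(f)^2\lesssim N^{C\eps}R$ for $f=f_\pm$.

\emph{Reduction to smoothed matrices.} Let $X'=(1-N^{-2L})^{1/2}X+N^{-L}\widetilde X$, where $\widetilde X$ is an independent Ginibre matrix of the same symmetry class. Then $X'$ is smoothed. We use the elementary bound
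\begin{equation}\label{eq:stab}
|\ell(A+P)-\ell(A)|\le 2N\|P\|/\lambda_1(A)\qquad\text{if }\|P\|\le\lambda_1(A)/2 .
\end{equation}
By Proposition~\ref{prop:input}(e) below, if $L$ is large enough, then for each $z$ we have $|\ell(X-z)-\ell(X'-z)|\le N^{-10}$ with probability $1-O(N^{-100})$. Writing $\ell(X-z)=\sum_i\log|\sigma_i-z|$ shows that $\E\int_\D|\ell(X-z)|^4\dif^2z\lesssim N^4$, and likewise for $X'$. As $|\Delta f|\lesssim N^{3/2}$, formula \eqref{eq:girko} and the Cauchy--Schwarz inequality show that $L_N(f)$ changes by $o(1)$ in $L^2$ when $X$ is replaced by $X'$. We may therefore assume that $X$ is smoothed.

\emph{Decomposition of the boundary.} Let $z_j$ be the points of $r\mathbf Z^2$ within distance $2r$ of $\partial\Omega$. Choose smooth functions $\vartheta_j$ supported in $D(z_j,r)$, with $|\nabla^m\vartheta_j|\lesssim r^{-m}$ and $\sum_j\vartheta_j=1$ on $\nb_r(\partial\Omega)$. By Assumption~\ref{ass:Omega}, a disk of radius $\varrho\ge r$ contains $O(\varrho/r)$ of the $z_j$, and their total number is $O(N^{3\eps}R)$. In the real case the strip $|\Im z|\le\varrho$ also contains $O(\varrho/r)$ of them. A dyadic summation gives
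\begin{equation}\label{eq:sum}
\sum_{i,j}\frac1{d(z_i,z_j)}\lesssim N^{7\eps}R .
\end{equation}

Let $\varphi:=f*\omega_0$. Its gradient is supported in $\nb_r(\partial\Omega)$, so $\Delta\varphi=\sum_j\mu_j$ with $\mu_j:=\operatorname{div}(\vartheta_j\nabla\varphi)$. We have $\int\mu_j=0$ and $\int|\mu_j|\lesssim(r/r_0)^2=N^{2\eps}$. Consequently
\[
L_N(\varphi)=\frac1{2\pi}\sum_j\int\mu_j(w)\,\Phi[w,z_j]\,\dif^2w .
\]
Proposition~\ref{prop:incr} and \eqref{eq:sum} yield $\E L_N(\varphi)^2\lesssim N^{C\eps}R$. Together with Proposition~\ref{prop:rough}, this completes the proof. \qed

\subsection*{Outline of the paper}
Section~\ref{sec:laws} collects the local laws. In Section~\ref{sec:rows} we average over finitely many rows, prove Proposition~\ref{prop:rough}, and derive a comparison theorem. Section~\ref{sec:heat} studies the heat extension of the log-determinant and proves Proposition~\ref{prop:incr}.

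\section{Local laws: set-up and results}\label{sec:laws}

Write $A=X-z=\sum_i\lambda_iu_iv_i^*$, with $\lambda_1\le\dots\le\lambda_N$ and unit singular vectors. Put
\[
\cR_\eta:=(A^*A+\eta^2)^{-1/2},\quad \cL_\eta:=(AA^*+\eta^2)^{-1/2},\quad \cR:=\cR_{1/N},\quad\cL:=\cL_{1/N}.
\]
A prime indicates that $z$ is replaced by $z'$. The resolvent of the Hermitization and its deterministic approximation are
\[
G^z(\ii\eta)=\begin{pmatrix}-\ii\eta&A\\A^*&-\ii\eta\end{pmatrix}^{-1}
=\begin{pmatrix}\ii\eta\cL_\eta^2&A\cR_\eta^2\\ \cR_\eta^2A^*&\ii\eta\cR_\eta^2\end{pmatrix},\qquad
M^z=\begin{pmatrix}m&-zu\\-\bar zu&m\end{pmatrix}.
\]
Here $m=m^z(\zeta)$ is the solution with $\Im m>0$ of $-1/m=\zeta+m-|z|^2/(\zeta+m)$ for $\Im\zeta>0$, and $u=m/(\zeta+m)$. It is the Stieltjes transform of a symmetric density $\rho^z$, which satisfies $\int\log|x|\,\rho^z(x)\dif x=(|z|^2-1)/2$. For $\zeta=\ii\eta$ with $\eta\le1$ we have $\|M^z\|\lesssim1$ and $\Im m\sim1$, and $m=\ii\sqrt{1-|z|^2}+O(\eta)$. The quantiles of $\rho^z$ are defined by $\int_0^{\gamma_i}\rho^z=i/(2N)$, and $\gamma_i\sim i/N$.

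\begin{proposition}[Known results]\label{prop:input}
Let $X$ be a real or complex i.i.d. matrix. There is $c>0$ such that, for fixed $\xi>0$, the following hold uniformly in the bulk and in $\eta,\eta'\in[N^{-1+\xi},1]$.
\begin{itemize}
\item[(a)] We have $(G^z-M^z)_{ab}\prec(N\eta)^{-1/2}$ and $\langle G^z-M^z\rangle\prec(N\eta)^{-1}$. The second bound holds for all $N^{-1}\le\eta\le N^2$. Moreover, $\|X\|\prec1$, and $\lambda_i-\gamma_i\prec N^{-1}$ for $i\le cN$.
\item[(b)] With $F=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, we have $\langle(G^z-M^z)F\rangle\prec1/(N\sqrt\eta)$.
\item[(c)] For $i,j\le cN$, we have $\langle u_i,v_j\rangle\prec N^{-1/2}+\delta_{ij}\gamma_i$.
\item[(d)] $\langle\Im G^z(\ii\eta)\Im G^{z'}(\ii\eta')\rangle\prec|z-z'|^{-2}$.
\item[(e)] There is a constant $B$ such that $\Prob(\lambda_1\le N^{-B})\lesssim N^{-100}$.
\end{itemize}
\end{proposition}

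Part (a) is the local law \cite[Theorem~3.1]{CESreal} with its standard consequences; see also \cite[Section~4.1]{CEK}. Part (b) is the averaged local law with one regular matrix from \cite[Section~4]{CEHS}; the matrix $F$ is regular on the imaginary axis. Part (c) is the thermalisation theorem \cite[Theorem~2.2]{CEHS}. Its deterministic diagonal term is $-z\Im u(\gamma_i)/\Im m(\gamma_i)$, which is $O(\gamma_i)$ because $u(0)$ is real. Part (d) follows from \cite[Lemma~3.3 and Theorem~3.4]{CEX}. Part (e) is the least singular value bound of \cite[Section~2]{TV08}. All these results are stated there for both symmetry classes, and the constants depend on $\chi$ only through the $C_p$.

By a grid argument, bounds on $G$, $\cR$ and $\cL$ hold simultaneously for all values of $z,z',\eta$.

Suppose now that the entries are independent and satisfy \eqref{eq:smoothed}. If $\lambda_1\le x$, then some row lies within distance $\sqrt Nx$ of the span of the others. The unit normal to this span has a coordinate of modulus at least $N^{-1/2}$. Therefore
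\begin{equation}\label{eq:tail}
\Prob(\lambda_1\le x)\le N^{L+3}x,\qquad\text{and so}\qquad \|\log\lambda_1\|_q\lesssim\log N\quad\text{for each fixed }q .
\end{equation}
In particular $\|\ell(X-z)\|_q\lesssim N\log N$. Such crude moment bounds allow us to pass from $\prec$ estimates to expectations, and we do so without further comment.

\begin{lemma}\label{lem:cons}
Simultaneously for all $z,z'$ and $a$,
\begin{equation}\label{eq:cons}
\cR_{aa}+\cL_{aa}\prec1,\qquad \Tr\cR\cL\prec N,\qquad \Tr\cR\cR'+\Tr\cL\cL'\prec\frac N{|z-z'|^2}.
\end{equation}
If $X$ is smoothed, then for each $z$ we have $\Phi(z)\prec1$ and $\|\Phi(z)\|_q\prec1$ for all fixed $q$.
\end{lemma}

\begin{proof}
With the sum running over dyadic $\eta\in[N^{-1+\xi},1]$, we have
\begin{equation}\label{eq:dyadic}
(x^2+N^{-2})^{-1/2}\lesssim N^\xi\Big(1+\sum_\eta\frac\eta{x^2+\eta^2}\Big).
\end{equation}
So the first bound in \eqref{eq:cons} follows from (a), and the third from (d) and $\Tr\cR\prec N$. For the second, expand $\Tr\cR\cL$ in singular vectors. By (c) and rigidity, the terms with $i,j\le cN$ contribute $O_\prec(N^{-1}(\Tr\cR)^2+N)$. In each remaining term one singular value is $\gtrsim1$, so these terms contribute $O(\Tr\cR)$.

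Let $F_\eta(A):=\frac12\sum_i\log(\lambda_i^2+\eta^2)$. Rigidity and \eqref{eq:tail} give $\ell(A)-F_{1/N}(A)\prec1$. We have $\partial_\eta F_\eta=N\langle\Im G^z(\ii\eta)\rangle$. Integrating (a) from $N^{-1}$ to $N^2$ gives $F_{1/N}(A)=\frac N2(|z|^2-1)+O_\prec(1)$.
\end{proof}

\section{Averaging over finitely many rows}\label{sec:rows}

In this section $X$ is smoothed and $k:=\lceil200/\eps\rceil$. Let $E$ be the $N\times k$ matrix formed by the first $k$ coordinate vectors, and let $J:=(0\ \ I_{N-k})$. We split $X$ into
\[
\Xi:=\sqrt NE^*X,\qquad Y:=JX,\qquad\text{and set}\qquad Y_z:=Y-zJ .
\]
Let $P_z$ be the orthogonal projection onto $\ker Y_z$, and let $Y_z^+:=Y_z^*(Y_zY_z^*)^{-1}$. The exponent $\xi\in(0,\eps/10)$ is chosen last and can be arbitrarily small. The constants in $N^{O(\xi)}$ may depend on $\eps$ and on the number of derivatives taken.

\subsection{The kernel of the remaining rows}

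\begin{lemma}\label{lem:good}
There is a $Y$-measurable event $\cG$ with $\Prob(\cG^c)\lesssim N^{-100}$ on which, for all $z,z'$, the matrix $Y_z$ has full rank and
\begin{gather}
\max_b\|P_ze_b\|\le N^{-1/2+\xi},\qquad\|P_zP_{z'}\|\le\frac{N^\xi}{\sqrt N|z-z'|},\label{eq:good1}\\
\max_{a,b}|(Y_z^+)_{ba}|\le N^{2\eps},\qquad\|Y_z^+JP_z\|\le N^{1/2+2\eps}.\label{eq:good2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: comparison with the full matrix.} Apply the Woodbury formula to $Y_z^*Y_z=A^*A-A^*EE^*A$. It gives
\[
\eta(Y_z^*Y_z+\eta^2)^{-1}=\eta\cR_\eta^2+\cR_\eta^2A^*E\,(\eta E^*\cL_\eta^2E)^{-1}E^*A\cR_\eta^2 .
\]
For $\eta\in[N^{-1+\xi'},1]$, with any fixed $\xi'>0$, the entrywise law shows that the inverse in the middle is bounded. It also shows that the diagonal entries of the right side are bounded. By \eqref{eq:dyadic},
\begin{equation}\label{eq:Ydiag}
\big((Y_z^*Y_z+N^{-2})^{-1/2}\big)_{bb}\prec1 .
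\end{equation}
Since $A\cR_\eta^3A^*\le\cL$, we have $\cR_\eta^2A^*EE^*A\cR_\eta^2\le\|E^*\cL E\|\,\cR_\eta$. Now take $\eta=N^{-1+\xi'}$ and use $P_z\le\eta^2(Y_z^*Y_z+\eta^2)^{-1}$. As $\xi'$ is arbitrary, we obtain the operator inequality
\begin{equation}\label{eq:PR}
P_z\le O_\prec(N^{-1})\,\cR .
\end{equation}
Together with \eqref{eq:cons} and $\|P_zP_{z'}\|^2\le\Tr P_zP_{z'}$, this proves \eqref{eq:good1} with very high probability. The same argument applies when any $k+1$ rows are removed.

The matrix $Y_zY_z^*$ is a principal submatrix of $AA^*$. Hence
\begin{equation}\label{eq:YL}
J^*(Y_zY_z^*+N^{-2})^{-1}J\le\cL^2,\qquad J^*(Y_zY_z^*+N^{-2})^{-1/2}J\le\cL,
\end{equation}
where the second inequality uses the operator monotonicity of the square root.

\emph{Step 2: the smallest singular value.} Fix $z$. The negative second moment identity \cite{TV10} states that $\Tr(Y_zY_z^*)^{-1}=\sum_a\mathrm{dist}_a^{-2}$, where $\mathrm{dist}_a$ is the distance from row $a$ of $Y_z$ to the span of its other rows. Condition on these other rows, and let the $k+1$ columns of $V$ be orthonormal vectors in their kernel. By Step~1, with very high probability every row $V_b$ of $V$ has norm at most $N^{-1/2+\xi}$. Moreover,
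\[
\sqrt N\,\mathrm{dist}_a\ge\Big\|\sum_b\chi_bV_b-y\Big\|,
\]
where $y$ is fixed and the $\chi_b$ are independent copies of $\chi$.

View $\sum_b\chi_bV_b$ as a vector in $\mathbf R^{2(k+1)}$. Its variances in two unit directions $\theta$ and $\ii\theta$ add up to one. It therefore has variance at least $1/2$ in all directions of some $(k+1)$-dimensional real subspace. On this subspace, Taylor expansion bounds its characteristic function by $e^{-|\theta|^2/8}$ for $|\theta|\le N^\eps$. Esseen's inequality \cite{Ess} then gives
\[
\Prob(\mathrm{dist}_a\le N^{-1/2-\eps})\lesssim N^{-\eps(k+1)}\le N^{-200}.
\]
Take a union bound over $a$ and over an $N^{-2}$-net of values of $z$. With probability $1-O(N^{-100})$, we get $\lambda_1(Y_z)\ge N^{-1-\eps}/2$ for all $z$.

\emph{Step 3.} On this event, each singular value $\lambda$ of $Y_z$ satisfies $\lambda^{-1}\lesssim N^\eps(\lambda^2+N^{-2})^{-1/2}$. The Cauchy--Schwarz inequality, \eqref{eq:Ydiag} and \eqref{eq:YL} give $(Y_z^+)_{ba}\prec N^\eps$. By \eqref{eq:PR}, \eqref{eq:YL} and $\|\cL\|\le N$,
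\[
\|Y_z^+JP_z\|^2\lesssim N^{2\eps}\Tr P_z\cL^2\prec N^{2\eps}\Tr\cR\cL\prec N^{1+2\eps}.
\]
This proves \eqref{eq:good2}.
\end{proof}

We now reduce $\det(X-z)$ locally to a $k\times k$ determinant. Work on $\cG$, fix a center $z_*$, and let the columns of $V_*$ be an orthonormal basis of $\ker Y_{z_*}$. Differentiating $Y_zP_z=0$ gives $\|\dif P_z\|\le2\|Y_z^+JP_z\|\,|\dif z|$. By \eqref{eq:good2}, it follows that $\|P_z-P_{z_*}\|\lesssim N^{-\eps}$ on $D(z_*,4r)$. On this disk define
\[
V(z):=P_zV_*(V_*^*P_zV_*)^{-1}.
\]
This is the unique solution of $V_*^*V=I$, $Y_zV=0$, so it is holomorphic in $z$. It satisfies $\|V(z)-V_*\|\lesssim N^{-\eps}$, and its rows have norm $O(N^{-1/2+\xi})$. Set
\[
S(z):=\sqrt NE^*(X-z)V(z)=\Xi V(z)-B(z),\qquad B(z):=\sqrt NzE^*V(z).
\]
Then $\|B(z)\|\lesssim N^\xi$. Multiplying $X-z$ on the right by the inverse of $\binom{V_*^*}{Y_z}$ produces a block triangular matrix, and hence
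\begin{equation}\label{eq:factor}
\det(X-z)=N^{-k/2}\det\begin{pmatrix}V_*^*\\Y_z\end{pmatrix}\det S(z).
\end{equation}
The middle factor is $Y$-measurable, holomorphic, and nonzero on the disk. Also, $\lambda_1(S(z))\gtrsim\lambda_1(X-z)$ and $\|S(z)\|\lesssim\sqrt N\|X-z\|$. By \eqref{eq:tail}, we conclude that $\ell(S(z))\prec1$ on $\cG$, and the same holds for its moments.

Finally, let $\widetilde\Xi$ be a $k\times N$ matrix of independent standard complex Gaussians, and put
\[
\psi(z):=\E\big[\ell(\widetilde\Xi V(z)-B(z))\,\big|\,Y\big].
\]

\subsection{A conditional normal approximation}

In the next lemma, an index $l=1,2$ refers to the construction above with center $z_l$.

\begin{lemma}\label{lem:clt}
Assume that $d:=d(z_1,z_2)\ge N^\eps$. On $\cG$, for $z\in D(z_1,2r)$ and $z'\in D(z_2,2r)$,
\begin{align*}
\E[\ell(S_1(z))\,|\,Y]&=\psi_1(z)+e_1(z)+q_1(z),\\
\E[\ell(S_1(z))\ell(S_2(z'))\,|\,Y]&=\psi_1(z)\psi_2(z')+e_{12}(z,z')+q_{12}(z,z'),
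\end{align*}
and the analogue of the first line holds for $l=2$. For each real derivative $\partial^\beta$ in $z,z'$, and for each of the error terms $e$ and $q$,
\[
|\partial^\beta\psi_l|\lesssim N^{O(\xi)}r^{-|\beta|},\qquad
|\partial^\beta e|\lesssim N^{O(\xi)}r^{-|\beta|}d^{-1},\qquad
\E|q|\mathbf 1_\cG\prec N^{-1+2\eps}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be a random element of $\C^{k\times k}$ with a radial Schwartz density, whose characteristic function $\widehat Z$ is supported in the unit ball. Take independent copies $Z_1,Z_2$, and set
\[
\kappa:=N^{-1/2+\eps},\qquad T_1:=\Xi V_1(z)+\kappa Z_1,\qquad T_2:=\Xi V_2(z')+\kappa Z_2 .
\]

\emph{Step 1: the density of $(T_1,T_2)$ given $Y$.} Put $\varsigma:=\E\chi^2\in\{0,1\}$. For small $\theta\in\C$,
\[
\log\E e^{\ii\Re(\chi\bar\theta)}=-\tfrac14|\theta|^2-\tfrac\varsigma4\Re\theta^2+\mathfrak r(\theta),\qquad|\nabla^j\mathfrak r(\theta)|\lesssim|\theta|^{(3-j)_+}.
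\]
For $\Theta=(\Theta_1,\Theta_2)$, let $\theta:=\Theta_1V_1^*+\Theta_2V_2^*$, a $k\times N$ matrix. If $|\Theta|\le2/\kappa$, its entries satisfy $|\theta_{ab}|\lesssim N^{-1/2+\xi}|\Theta|=o(1)$. In this range the characteristic function of $(T_1,T_2)$ equals
\begin{equation}\label{eq:char}
\widehat Z(\kappa\Theta_1)\widehat Z(\kappa\Theta_2)\exp\Big(-\tfrac14\|\Theta_1V_1^*\|_{\rm HS}^2-\tfrac14\|\Theta_2V_2^*\|_{\rm HS}^2+\mathcal E\Big),
\end{equation}
and outside this range it vanishes. Here
\[
\mathcal E=-\tfrac12\Re\Tr\Theta_1V_1^*V_2\Theta_2^*-\tfrac\varsigma4\Re\Tr\theta\theta^{\mathfrak t}+\sum_{a,b}\mathfrak r(\theta_{ab}).
\]
By \eqref{eq:good1}, $\|V_1^*V_2\|\lesssim N^\xi/d$. In the real case $\overline{P_z}=P_{\bar z}$, so the same bound holds for all the matrices $V_l^{\mathfrak t}V_{l'}$. These matrices are holomorphic or antiholomorphic in each variable on the disks of radius $4r$. By Cauchy's estimates, their bounds persist under differentiation, at the cost of $r^{-1}$ per derivative. The same is true for the rows of $V_l$ and for $B_l$.

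It follows that $|\mathcal E|=o(1)|\Theta|^2$. Using $N^{-1/2}\lesssim1/d$, it also follows that $\mathcal E$ and each of its derivatives in $(\Theta,z/r,z'/r)$ are $O(N^{O(\xi)}d^{-1}(1+|\Theta|)^3)$. Further, $\widehat Z(\kappa\Theta_l)-1$ and its derivatives are $O(\kappa^2(1+|\Theta|)^2)$.

Consequently, the characteristic function differs from its Gaussian counterpart, in which $\mathcal E=0$ and $\widehat Z=1$, by $O(N^{O(\xi)}d^{-1}e^{-|\Theta|^2/20})$. The same bound holds for each derivative. Let $\mathfrak p$ be the density of $(T_1,T_2)$, and let $\mathfrak g_l$ be the density of $\widetilde\Xi V_l$. Fourier inversion gives, for all fixed $\beta,j,n$,
\begin{equation}\label{eq:dens}
\big|\partial^\beta\nabla_T^j(\mathfrak p-\mathfrak g_1\otimes\mathfrak g_2)(T)\big|\lesssim N^{O(\xi)}r^{-|\beta|}d^{-1}(1+|T|)^{-n}.
\end{equation}

\emph{Step 2: the smooth terms.} Define $\ell_\kappa(S):=\E_Z\,\ell(S+\kappa Z)$. Then
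\[
\E[\ell_\kappa(S_1)\ell_\kappa(S_2)\,|\,Y]=\int\ell(S)\ell(S')\,\mathfrak p(S+B_1,S'+B_2)\,\dif S\,\dif S' .
\]
All derivatives in $z,z'$ can be placed on the density. For large $n$ we have
\[
\int|\ell(S)|(1+|S+B|)^{-n}\dif S\lesssim\log(2+\|B\|).
\]
Thus \eqref{eq:dens} proves the two expansions with $\ell_\kappa$ in place of $\ell$ and with $q=0$. The bounds on $\psi_l$ follow in the same way, because the covariance $V_l^*V_l$ is close to the identity.

\emph{Step 3: removal of the regularization.} Averaging over the phase of $Z$ and applying Jensen's formula gives
\[
0\le\ell_\kappa(S)-\ell(S)\le k\,\E_Z\log_+\frac{\kappa\|Z\|}{\lambda_1(S)}\lesssim\log\Big(1+\frac{\kappa^2}{\lambda_1(S)^2}\Big).
\]
By \eqref{eq:dens}, the density of $T_l$ is $O((1+|T|)^{-n})$. If $\lambda_1(T_l-B_l)\le x$, then some row of this matrix lies within distance $\sqrt kx$ of a complex hyperplane containing the other rows. Integrating over that row first shows that this event has conditional probability $O(x^2)$. Since $Z_l$ is independent of $S_l$ and is bounded with positive probability, we deduce
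\[
\Prob(\lambda_1(S_l)\le x\,|\,Y)\lesssim x^2\qquad\text{for }x\ge\kappa .
\]
We sum dyadically over $\lambda_1(S_l)\ge\kappa$, and use \eqref{eq:tail} on the event $\lambda_1(S_l)<\kappa$. The result is $\E|\ell_\kappa(S_l)-\ell(S_l)|\mathbf 1_\cG\prec\kappa^2$. As $\ell(S_l)\prec1$ and $\ell_\kappa(S_l)\prec 1$, this bounds $q_l$ and $q_{12}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rough}}

With $z_j$ and $\vartheta_j$ as in Section~\ref{sec:proofmain}, write $f-f*\omega_0=\sum_jg_j$, where $g_j:=\vartheta_j(f-f*\omega_0)$. Then $|g_j|\lesssim1$, and Assumption~\ref{ass:Omega} gives
\[
\int|\Delta g_j|\lesssim r/h+N^{2\eps}\lesssim N^{1/4}.
\]
By \eqref{eq:sum}, it suffices to show that
\begin{equation}\label{eq:pair}
|\E L_N(g_i)L_N(g_j)|\lesssim N^{C\eps}/d(z_i,z_j).
\end{equation}
Apply \eqref{eq:girko} and Lemma~\ref{lem:cons} to a bump function on the scale $N^{-1/2}$. This shows that the number of eigenvalues in $D(z_j,r)$ has all moments $O_\prec(1)$. Hence $\|L_N(g_j)\|_2\prec1$, which proves \eqref{eq:pair} when $d(z_i,z_j)<N^\eps$.

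Suppose that $d(z_i,z_j)\ge N^\eps$. For every smooth function $\phi$ on $D(z_j,2r)$, the evenness and the vanishing moments of $\omega$ give
\begin{equation}\label{eq:deconv}
\Big|\int g_j\phi\Big|=\Big|\int f\,\big(\vartheta_j\phi-(\vartheta_j\phi)*\omega_0\big)\Big|\lesssim r^2N^{-\eps p}\max_{m\le p}r^m\|\nabla^m\phi\|_\infty .
\end{equation}
Taking $\phi=1$ shows that $N\int g_j=O(N^{-2})$. On $\cG$, the factorization \eqref{eq:factor} with center $z_j$ therefore gives
\[
L_N(g_j)=\frac1{2\pi}\int\Delta g_j(z)\,\ell(S_j(z))\,\dif^2z+O(N^{-2}).
\]
The event $\cG^c$ is negligible because $|L_N(g_j)|\lesssim N$. We insert Lemma~\ref{lem:clt} and estimate its three terms.
\begin{itemize}
\item For the product term, \eqref{eq:deconv} gives $\int\Delta g_j\,\psi_j=\int g_j\Delta\psi_j=O(N^{-1})$.
\item For the term $e_{12}$, we move both Laplacians onto $e_{12}$ and use $\int|g_j|\lesssim r^2$. The result is $O(N^{O(\xi)}/d)$.
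\item The term $q_{12}$ contributes $O_\prec(N^{1/2}N^{-1+2\eps})=O_\prec(N^{2\eps}/d)$.
\end{itemize}
This proves \eqref{eq:pair}. \qed

\subsection{Comparison of two entry distributions}

\begin{proposition}\label{prop:comp}
Let $\chi$ and $\chi'$ be smoothed and belong to the same symmetry class. Assume that their mixed moments in the real and imaginary parts agree up to order three, and differ by $O(s)$ at order four. Then
\[
\big|\E^\chi\Phi(z)\Phi(z')-\E^{\chi'}\Phi(z)\Phi(z')\big|\lesssim N^{C\eps}\Big(\frac1{d(z,z')}+s\Big).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cons} we may assume that $d:=d(z,z')\ge N^\eps$. Let $\Gamma(z)=\Gamma(Y,z)$ be the expectation of $\Phi(z)$ given $Y$, after $\Xi$ has been replaced by $\widetilde\Xi$. Formula \eqref{eq:factor} at the center $z_*=z$ is valid whenever $Y_z$ has full rank, and it gives
\[
\Phi(z)-\Gamma(z)=\ell(S(z))-\psi(z).
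\]
Since $|\psi(z)|\lesssim\log N$, we get $\Gamma(z)\prec1$, also in every $L^q$. We now expand the product $\Phi(z)\Phi(z')$ and apply Lemma~\ref{lem:clt} with $z_1=z$ and $z_2=z'$. This yields
\[
\E\Phi(z)\Phi(z')=\E H(Y)+O(N^{C\eps}/d),\qquad H(Y):=\Gamma(z)\Gamma(z').
\]
It remains to compare the expectations of $H$.

\emph{Smoothness in one entry.} On $\cG$, replace $Y$ by $Y+\zeta e_ae_b^{\mathfrak t}$, where $\zeta\in\C$ and $|\zeta|\le N^{-4\eps}$. Keep $V=V_*$ in the top block of \eqref{eq:factor}. The inverse of $\binom{V^*}{Y_z}$ is $(V\ \ Y_z^+)$. So the middle determinant in \eqref{eq:factor} is multiplied by $1+\zeta(Y_z^+)_{ba}$, and $V$ is replaced by
\[
V_\zeta=V-\frac{\zeta\,Y_z^+e_a\,e_b^{\mathfrak t}V}{1+\zeta(Y_z^+)_{ba}} .
\]
Let $B_\zeta:=\sqrt NzE^*V_\zeta$. By Lemma~\ref{lem:good}, the matrices $V_\zeta$ and $B_\zeta$ are holomorphic in $\zeta$, and
\[
\|V_\zeta-V\|+\|B_\zeta-B\|\lesssim N^{3\eps}|\zeta| .
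\]
The quantity $\psi$ depends only on $V_\zeta^*V_\zeta$ and $B_\zeta$. Differentiating the Gaussian density shows that its derivatives in these two arguments are $O(\log N)$.

Therefore, outside an event of probability $O(N^{-100})$, all derivatives of order at most five of $\zeta\mapsto H(Y+\zeta e_ae_b^{\mathfrak t})$ are $O(N^{C\eps})$ on $|\zeta|\le2N^{-1/4}$. Let $Y^0$ be $Y$ with the $(a,b)$ entry set to zero. Since $Y_{ab}\prec N^{-1/2}$, the same bounds hold for $\zeta\mapsto H(Y^0+\zeta e_ae_b^{\mathfrak t})$ on $|\zeta|\le N^{-1/4}$, again outside an event of probability $O(N^{-100})$. This last event is determined by $Y^0$ alone.

\emph{Interpolation.} For $t\in[0,1]$, let the entries have the mixture law $(1-t)\,\mathrm{law}(\chi)+t\,\mathrm{law}(\chi')$. This again defines a smoothed i.i.d. matrix, so the preceding bounds apply to it. We have
\[
\frac{\dif}{\dif t}\E H(Y)=\sum_{a,b}\E\Big[H\big(Y^0+N^{-1/2}\chi'e_ae_b^{\mathfrak t}\big)-H\big(Y^0+N^{-1/2}\chi e_ae_b^{\mathfrak t}\big)\Big],
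\]
where $\chi$ and $\chi'$ are independent of $Y^0$. By \eqref{eq:tail}, both terms have $L^2$ norm at most $N^5$. The exceptional event and the events $|\chi|,|\chi'|>N^{1/4}$ are therefore negligible. A fourth order Taylor expansion bounds each summand by $O(N^{C\eps}(sN^{-2}+N^{-5/2}))$. Summing over $a,b$ and using $N^{-1/2}\lesssim1/d$ completes the proof.
\end{proof}

\section{The heat extension of the log-determinant: Proof of Proposition~\ref{prop:incr}}\label{sec:heat}

Let $\widetilde X$ be a complex Ginibre matrix. For $A\in\C^{N\times N}$ and $\tau>0$, define
\[
\Psi_\tau(A):=\E\,\ell(A+\sqrt\tau\widetilde X).
\]
We use complex noise here in both symmetry classes. The function $\Psi_\tau$ is smooth and depends only on the singular values of $A$. It solves $\partial_\tau\Psi_\tau=N^{-1}\sum_{a,b}\partial_{ab}\bar\partial_{ab}\Psi_\tau$, where $\partial_{ab}$ is the Wirtinger derivative in $A_{ab}$.

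\subsection{Bounds on the derivatives}

\begin{lemma}\label{lem:deriv}
Let $A,A'$ be arbitrary matrices, and define $\cR,\cL,\cR',\cL'$ from them as in Section~\ref{sec:laws}. Then
\begin{align*}
\Big|\sum_{a,b}\partial_{ab}\Psi_\tau(A)\,\overline{\partial_{ab}\Psi_\tau(A')}\Big|&\lesssim\Big(1+\frac1{N\tau}\Big)\big(\Tr\cR\cR'+\Tr\cL\cL'\big),\\
\Big|\sum_{a,b}\partial_{ab}^2\Psi_\tau(A)\Big|&\lesssim\Big(1+\frac1{N\tau}\Big)\big(\Tr\cR\overline\cR+\Tr\cL\overline\cL\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\rho:=\sqrt{\tau/N}$ and $\Lambda:=\operatorname{diag}(\lambda_i)$. We first show that, at the point $\Lambda$,
\begin{equation}\label{eq:diagbd}
|\partial_{ii}\Psi_\tau|\lesssim\frac1{\lambda_i+\rho},\qquad
|\partial_{ii}\partial_{jj}\Psi_\tau|+|\partial_{ij}\partial_{ji}\Psi_\tau|\lesssim\frac1{(\lambda_i+\rho)(\lambda_j+\rho)}.
\end{equation}
Take a two-element set $I$ containing $i$ and $j$, and let $\zeta$ be a small matrix supported on $I\times I$. It suffices to show that the first two derivatives of $\zeta\mapsto\Psi_\tau(\Lambda+\zeta(\Lambda+\rho))$ are bounded near zero.

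Condition on the rows of $\Lambda+\sqrt\tau\widetilde X$ outside $I$, which do not depend on $\zeta$. Let the two columns of $V$ be an orthonormal basis of their kernel. Let $V_I$ be the $2\times2$ matrix formed by the rows $I$ of $V$, and let $B:=\rho^{-1}(\Lambda V)_I$. Up to a term independent of $\zeta$, the log-determinant equals
\[
\ell\big(Z+(1+\zeta)B+\zeta V_I\big)=\ell(1+\zeta)+\ell\big(B+(1+\zeta)^{-1}(Z+\zeta V_I)\big),
\]
where $Z$ is now a standard complex Gaussian $2\times2$ matrix. Since $\|V_I\|\le1$, the matrix $(1+\zeta)^{-1}(Z+\zeta V_I)$ has a Gaussian density depending smoothly on $\zeta$, with uniform bounds. Differentiating this density bounds the derivatives of the expectation by $C+C(\Var\ell(B+Z))^{1/2}$.

This variance is bounded uniformly in $B$. Indeed, the determinant is affine in each entry of $Z$, and $\sup_y\Var\log|y+Z_{11}|<\infty$, so the Efron--Stein inequality applies. This proves \eqref{eq:diagbd}.

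Conjugation by diagonal unitary matrices preserves both $\Psi_\tau$ and $\Lambda$. Hence the derivatives in \eqref{eq:diagbd} are the only holomorphic derivatives of order one or two that can be nonzero at $\Lambda$. Transforming back with the singular vectors of $A$ and $A'$, we bound the left sides in the lemma by constant multiples of
\[
\sum_{i,j}\frac{|\langle u_i,u_j'\rangle\langle v_i,v_j'\rangle|}{(\lambda_i+\rho)(\lambda_j'+\rho)}\qquad\text{and}\qquad
\sum_{i,j}\frac{|\langle u_i,\bar u_j\rangle\langle v_i,\bar v_j\rangle|}{(\lambda_i+\rho)(\lambda_j+\rho)},
\]
respectively. To conclude, use $2|xy|\le|x|^2+|y|^2$ and
\[
(\lambda+\rho)^{-1}\lesssim\big(1+(N\tau)^{-1/2}\big)(\lambda^2+N^{-2})^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Relaxation}

The next lemma is deterministic. It shows that the gradient of $\Psi_\tau$ is close to that of a regularized log-determinant.

\begin{lemma}\label{lem:grad}
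Fix $c_0>0$. Let $\Lambda=\operatorname{diag}(\lambda_i)$ with $\lambda_i>0$, and put $a_i:=N\lambda_i^2/\tau$. Suppose that $K$ is sufficiently large and that
\begin{equation}\label{eq:cond}
\Big|\sum_m\frac1{a_m+K}-1\Big|\le K^{-2/3},\qquad\#\{m:a_m\le K\}\ge c_0K .
\end{equation}
Then, with a constant depending only on $c_0$,
\[
\lambda_i\frac{\partial}{\partial\lambda_i}\Psi_\tau(\Lambda)=\frac{a_i}{a_i+K}+O(K^{-1/2})\,\frac K{a_i+K}.
\]
\end{lemma}

\begin{proof}
Rescale so that the noise has entries of unit variance and the mean is $\operatorname{diag}(\sqrt{a_m})$. Let $n$ be a unit null vector of the rows other than $i$, and put $x_m:=|n_m|^2$. The law of $(x_m)$ does not depend on $a_i$. Up to a term independent of $a_i$, the log-determinant is $\log|\sqrt{a_i}\,n_i+g|$, where $g$ is an independent standard complex Gaussian. For $y>0$ we have $y\,\partial_y\E\log|y+g|=\Prob(|g|<y)=1-e^{-y^2}$. Hence
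\begin{equation}\label{eq:lap}
\lambda_i\partial_{\lambda_i}\Psi_\tau=1-\E e^{-a_ix_i}.
\end{equation}

\emph{The law of $n$.} Fix a unit vector $n$. In an orthonormal basis starting with $n$, write the $N-1$ rows as $(y,C)$, where $C$ is square. Their kernel is spanned by $(1,-C^{-1}y)$. By a change of variables, the density of $-C^{-1}y$ at zero is proportional to $e^{-\|\E y\|^2}\E|\det C|^2$. Up to a constant, this is the density of the kernel at $n$ with respect to the unitarily invariant measure.

Let $\mathsf C:=\E C$. Expanding the determinant into orthogonal terms gives
\[
\E|\det C|^2=\int_0^\infty e^{-u}\det(\mathsf C\mathsf C^*+u)\,\dif u .
\]
The matrix $\mathsf C\mathsf C^*$ is a rank one perturbation of $\operatorname{diag}(a_m)_{m\ne i}$, and
\[
\det(\mathsf C\mathsf C^*+u)=\prod_{m\ne i}(a_m+u)\cdot\Big(x_i+\sum_{m\ne i}\frac{u\,x_m}{a_m+u}\Big).
\]
Under the invariant measure, $(x_m)$ is uniform on the simplex $\sum_mx_m=1$. So the actual density of $(x_m)$ on this simplex is proportional to
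\[
e^{-\sum_{m\ne i}a_mx_m}\Big(x_i+\sum_{m\ne i}b_mx_m\Big),\qquad b_m:=\int\frac u{a_m+u}\,\nu(\dif u).
\]
Here $\nu$ is the probability measure on $(0,\infty)$ with density proportional to $e^{-u}\prod_{m\ne i}(a_m+u)$.

Let $f_0$ be the density of a sum of independent exponential variables with rates $a_m+K$, $m\ne i$. Let $f_m$ be the density of this sum after adding one more exponential variable with rate $a_m+K$. We substitute $\sum_{m\neq i}x_m=1-x_i$ and integrate out these variables. The density of $x_i$ at $x\ge0$ is then proportional to $e^{-Kx}Q(x)$, where
\[
Q(x):=xf_0(1-x)+\sum_{m\ne i}\frac{b_m}{a_m+K}f_m(1-x).
\]

\emph{The function $Q$ is almost constant.} Let $f$ be any of the densities $f_0,f_m$. By \eqref{eq:cond}, it has mean $1+O(K^{-2/3})$ and variance $O(1/K)$. Its characteristic function is bounded by $(1+\theta^2/4K^2)^{-(c_0K-1)/2}$, so that $\|f\|_\infty\lesssim K^{1/2}$ and $\|f'\|_\infty\lesssim K$. A log-concave density with variance $v$ is at least $1/(8\sqrt v)$ at its mean \cite[Section~5]{LV}. Therefore $f(1)\sim K^{1/2}$, and
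\[
f(1-x)=f(1)\big(1+O(xK^{1/2})\big)\qquad\text{for all }x\ge0 .
\]
For $u\le K/2$, condition \eqref{eq:cond} gives
\[
\sum_{m\ne i}\frac1{a_m+u}\ge1-O(K^{-2/3})+\frac{c_0K-1}{6K}>1 .
\]
Thus the density of $\nu$ increases on $[0,K/2]$, and $\nu([K/4,\infty))\ge1/2$. It follows that $b_m\ge1/10$ whenever $a_m\le K$, and so $\sum_{m\neq i}b_m/(a_m+K)\gtrsim1$. We conclude that $Q(x)=Q(0)(1+O(xK^{1/2}))$. Hence
\[
\E e^{-a_ix_i}=\frac{\int_0^\infty e^{-(a_i+K)x}Q(x)\,\dif x}{\int_0^\infty e^{-Kx}Q(x)\,\dif x}=\frac K{a_i+K}\big(1+O(K^{-1/2})\big).
\]
Inserting this into \eqref{eq:lap} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:relax}
Let $N^{-1+\eps}\le s\le3N^{-1/2}$, and let $X_0=\sqrt{1-s}\,X$ for a smoothed real or complex i.i.d. matrix $X$. If $|z-w|\le N^{-1/2}$, then
\begin{equation}\label{eq:relax}
\Psi_s(X_0-z)-\Psi_s(X_0-w)=\frac N2(|z|^2-|w|^2)+O_\prec\big((Ns)^{-1/2}\big).
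\end{equation}
\end{lemma}

\begin{proof}
Put $\eta:=s\sqrt{1-|z|^2}$ and $K:=N\eta^2/s\sim Ns$. Let $\lambda_i$ be the singular values of $X_0-y$, where $y\in\{z,w\}$, and let $a_i=N\lambda_i^2/s$. Proposition~\ref{prop:input} applies after rescaling by $\sqrt{1-s}$, and $\gamma_i$ denotes the rescaled quantiles. By the averaged law,
\[
\sum_i\frac1{a_i+K}=\frac s\eta\cdot\frac1N\sum_i\frac\eta{\lambda_i^2+\eta^2}=1+O(N^{-1/2})+O_\prec(K^{-1})=1+O_\prec(K^{-1}).
\]
By rigidity, $\lambda_i\le\eta$ for all $i\le c_0K+1$, if $c_0$ is small. Thus \eqref{eq:cond} holds with very high probability.

Let $q(\lambda):=\log(1+\eta^2/\lambda^2)$. We have $|q'(\lambda)|\le2/\lambda$ and $N\eta^2\lesssim1$. Rigidity, together with \eqref{eq:tail} for the first few indices, gives
\begin{equation}\label{eq:qsum}
\sum_{i\le cN}|q(\lambda_i)-q(\gamma_i)|+\sum_{i>cN}q(\lambda_i)\prec1 .
\end{equation}
Consider the set of positive sequences that satisfy the first condition in \eqref{eq:cond}, have $\lambda_i\le\eta$ for $i\le c_0K+1$, and make the left side of \eqref{eq:qsum} at most $N^\xi$. This set does not depend on the entry distribution.

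Join two such sequences $\lambda,\tilde\lambda$ by the path along which each quantity $(\lambda_i^2+\eta^2)^{-1}$ is affine. Every coordinate is monotone along this path, and \eqref{eq:cond} is preserved. With $F_\eta=\frac12\sum_i\log(\lambda_i^2+\eta^2)$, Lemma~\ref{lem:grad} states that
\[
|\partial_{\lambda_i}(\Psi_s-F_\eta)|\lesssim K^{-1/2}|q'(\lambda_i)| .
\]
So $\Psi_s-F_\eta$ changes along the path by at most $CK^{-1/2}\sum_i|q(\lambda_i)-q(\tilde\lambda_i)|\lesssim N^\xi K^{-1/2}$. Hence $(\Psi_s-F_\eta)(X_0-y)$ equals a deterministic constant up to $O_\prec(K^{-1/2})$.

Next, $\partial_yF_\eta(X-y)=-N\langle G^y(\ii\eta)F\rangle$. By Proposition~\ref{prop:input}(b), this derivative is deterministic up to $O_\prec(\eta^{-1/2})$, and the same holds for $X_0$. Integrating along the segment from $w$ to $z$ produces an error $O_\prec((N\eta)^{-1/2})$.

Thus the left side of \eqref{eq:relax} equals $b+O_\prec((Ns)^{-1/2})$. The number $b$ is deterministic, and it depends neither on the entry distribution nor on the symmetry class. To identify it, let $X$ be a complex Ginibre matrix and take expectations. The left side becomes $\E\ell(\widetilde X-z)-\E\ell(\widetilde X-w)$. The eigenvalue density of $\widetilde X$ is radial, and it equals $N/\pi$ up to an exponentially small error on compact subsets of $\D$ \cite{Gin}. This difference is therefore $\frac N2(|z|^2-|w|^2)$ up to an exponentially small error.
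\end{proof}

\subsection{Proof of Proposition~\ref{prop:incr}}

Since $\eps$ is arbitrary, it suffices to prove the bound $N^{C\eps}/d$, where $d:=d(z,z')$. By Lemma~\ref{lem:cons} we may assume that $d\ge N^\eps$. Replacing $z$ by $w$, or $z'$ by $w'$, changes $d$ only by $O(1)$. Set
\[
s:=d/N,\qquad\text{so that}\qquad N^{-1+\eps}\le s\le3N^{-1/2}\quad\text{and}\quad s\lesssim1/d .
\]

\emph{Step 1: adding a Gaussian component.} Let $\mathfrak b$ be a Bernoulli variable with mean $(1-2s)^3$. Let $g$ be a standard Gaussian of the same symmetry class as $\chi$, with $\chi,\mathfrak b,g$ independent. Define
\[
\chi':=(1-2s)^{-1}\mathfrak b\chi+\sqrt{2s}\,g .
\]
The mixed moments of $\chi$ and $\chi'$ agree up to order three and differ by $O(s)$ at order four. By Proposition~\ref{prop:comp}, we may replace $\chi$ by $\chi'$. We realize the corresponding matrix as the endpoint $X_s$ of the flow
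\[
X_u=X_0+N^{-1/2}W_u,\qquad0\le u\le s .
\]
Here $W$ is a matrix of independent standard Brownian motions of the same class as $\chi$. The initial matrix $X_0$ is independent of $W$ and contains the other half of the Gaussian component. Each $X_u/\sqrt{1-s+u}$ is a smoothed i.i.d. matrix, so \eqref{eq:cons} applies to $X_u$.

\emph{Step 2: It\^o's formula.} For $u<s$ let
\[
M_u:=\Psi_{s-u}(X_u-z)-\Psi_{s-u}(X_u-w)-\frac N2(|z|^2-|w|^2),
\]
and define $M_u'$ in the same way from $z',w'$. We stop at the time $u_1:=s-N^{-L'}$. If $L'$ is a large constant, then \eqref{eq:stab} and \eqref{eq:tail} give $\|\Phi[z,w]-M_{u_1}\|_2\le N^{-1}$, where $\Phi$ is evaluated at $X_s$. Recall that $\varsigma=\E\chi^2$. By the heat equation,
\[
\dif\,\Psi_{s-u}(X_u-z)=\frac2{\sqrt N}\Re\sum_{a,b}\partial_{ab}\Psi_{s-u}\,\dif W_{ab}+\frac\varsigma N\Re\sum_{a,b}\partial_{ab}^2\Psi_{s-u}\,\dif u .
\]
Accordingly, write $M_{u_1}=M_0+\mathfrak m+\mathfrak d$, with martingale part $\mathfrak m$ and drift $\mathfrak d$. The drift vanishes in the complex case.

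The covariation of the martingale terms at $z$ and $z'$ has density
\[
\frac2N\Re\sum_{a,b}\partial_{ab}\Psi_{s-u}(X_u-z)\Big(\overline{\partial_{ab}\Psi_{s-u}(X_u-z')}+\varsigma\,\partial_{ab}\Psi_{s-u}(X_u-z')\Big).
\]
In the real case $\overline{X_u-z}=X_u-\bar z$, and $\partial_{ab}\Psi_\tau(\bar A)=\overline{\partial_{ab}\Psi_\tau(A)}$. The term with $\varsigma$ therefore involves the pair $(z,\bar z')$, and the drift involves the pair $(z,\bar z)$. By Lemma~\ref{lem:deriv}, \eqref{eq:cons} and the definition of $d$, both densities are $O_\prec\big((1+\frac1{N\tau})N/d^2\big)$, where $\tau=s-u$. Hence
\begin{equation}\label{eq:mart}
|\E\,\mathfrak m\mathfrak m'|+\|\mathfrak d\|_2+\|\mathfrak d'\|_2\prec\frac N{d^2}\int_{N^{-L'}}^s\Big(1+\frac1{N\tau}\Big)\dif\tau\prec\frac{Ns}{d^2}=\frac1d .
\end{equation}
For the initial values, Lemma~\ref{lem:relax} gives
\begin{equation}\label{eq:init}
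\|M_0\|_2\,\|M_0'\|_2\prec\frac1{Ns}=\frac1d .
\end{equation}

\emph{Step 3: conclusion.} We have shown that $\Phi[z,w]=M_0+\mathfrak m$ up to an error of size $O_\prec(1/d)$ in $L^2$, and likewise for $\Phi[z',w']$. Both increments have $L^2$ norm $O_\prec(1)$ by Lemma~\ref{lem:cons}. The martingale parts are orthogonal to the initial values. Therefore, by \eqref{eq:mart} and \eqref{eq:init},
\[
\E\,\Phi[z,w]\Phi[z',w']=\E M_0M_0'+\E\,\mathfrak m\mathfrak m'+O_\prec(1/d)=O_\prec(1/d).
\]
This proves Proposition~\ref{prop:incr}, and with it Theorems~\ref{thm:complex} and~\ref{thm:real}. \qed

\end{document}
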